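\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\title{The finite sphere packing problem in dimension $24$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp finite form of the theorem of Cohn, Kumar, Miller,
Radchenko, and Viazovska on sphere packing in $\R^{24}$. For every number of
balls and every value of the boundary parameter, the parametric density of a
packing is at most the larger of the density of the Leech lattice and that of
a straight row of balls. This is the strong sausage conjecture of Betke,
Henk, and Wills in twenty-four dimensions. One of the inequalities in the
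proof also establishes L.~Fejes T\'oth's sausage conjecture in all dimensions
$n\ge 15$.
\end{abstract}

\maketitle

\section{Introduction}

The finite sphere packing problem asks how little room is needed for $N$
nonoverlapping unit balls. Let $B$ be the closed unit ball in $\R^n$, and let
$\kappa_n$ be its volume. A \emph{packing} will mean a set $X\subset\R^n$ of
centers, any two of which are at distance at least $2$. If $X$ has $N$ points
and $\rho>0$, its \emph{parametric density} is
\[
\delta_\rho(X)=\frac{N\kappa_n}{\vol(\conv X+\rho B)}.
\]
For $\rho=1$ the denominator is the volume of the convex hull of the balls.
Large values of $\rho$ favor round clusters, while small values favor the
\emph{sausage} $S_N$, which consists of $N$ collinear points with consecutive
distances $2$. See \cite{HW} for a survey.

L.~Fejes T\'oth \cite{FT} conjectured that sausages are optimal when $\rho=1$
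and $n\ge5$. Betke, Henk, and Wills \cite{BHW} proved this for $n\ge13387$,
and the best result we know of is that of Betke and Henk \cite{BH}, for
$n\ge42$. The \emph{strong sausage conjecture} of Betke, Henk, and Wills
(see \cite{BHW}, \cite{HW}) concerns all $\rho$ at once. It predicts that no
finite packing is denser than both the sausage and the best infinite packing.
In the plane, the passage from sausages to infinite packings is described by
the inequality of Groemer \cite{Gro} and Oler \cite{O}. To our knowledge, the
conjecture has not been proved in any dimension greater than two.

In $\R^{24}$, Cohn, Kumar, Miller, Radchenko, and Viazovska \cite{CKMRV},
following Viazovska's work in $\R^8$ \cite{V}, showed that no infinite
packing exceeds the density $\kappa_{24}=\pi^{12}/12!$ of the Leech lattice.
We extend their bound to all finite packings:

\begin{theorem}\label{thm:main}
Let $X\subset\R^{24}$ be a packing with $N\ge1$ points. For every $\rho>0$,
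\[
\delta_\rho(X)\le\max\left\{\frac{\pi^{12}}{12!},\ \delta_\rho(S_N)\right\}.
\]
Equivalently,
\[
\vol(\conv X+\rho B)\ge
\min\big\{N,\ \kappa_{24}\rho^{24}+2(N-1)\kappa_{23}\rho^{23}\big\}.
\]
The inequality is strict unless $X$ is a sausage.
\end{theorem}

For large $N$ the two terms in the minimum balance at
\[
\rho_0=(2\kappa_{23})^{-1/23}=1.23619\dots\,.
\]
At this value we obtain an analogue of the Groemer--Oler inequality.

\begin{corollary}\label{cor:main}
A packing contained in a nonempty compact convex set $K\subset\R^{24}$ has at
most
\begin{equation}\label{eq:oler}
1+\vol(K+\rho_0B)-\vol(\rho_0B)
\end{equation}
points, and $\rho_0$ cannot be replaced by a smaller number. For
$\rho\le\rho_0$ and every $N$, the sausage is the unique packing of $N$ balls
that maximizes $\delta_\rho$. For $\rho\ge\rho_0$, the greatest value of
$\delta_\rho$ for $N$ balls tends to $\pi^{12}/12!$ as $N\to\infty$.
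\end{corollary}

Indeed, $\kappa_{24}\rho_0^{24}<1$, so the second term of the minimum is the
smaller one when $\rho\le\rho_0$. Segments of even length attain
\eqref{eq:oler}. The limit in the last assertion is attained by the $N$
points of the Leech lattice closest to the origin. In the terminology of
\cite{HW}, the sausage radius and the critical radius of the
$24$-dimensional ball are therefore both equal to $\rho_0$.

Taking $K$ to be a large ball in \eqref{eq:oler} recovers the density bound
of \cite{CKMRV}. In the other direction, that bound and an averaging argument
from \cite{BHW} give $\delta_\rho(X)\le\pi^{12}/12!$ for $\rho\ge2$, which is
the closest earlier result. The theorem of \cite{CKMRV} has also been
extended to energy minimization \cite{UO} and made stable \cite{BRR}, and its
auxiliary function has been applied to stealthy point processes \cite{CCV}.
Those results do not determine the boundary correction studied here.

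Part of our argument works in every dimension, and it lowers the threshold in
Fejes T\'oth's conjecture from $42$ to $15$.

\begin{theorem}\label{thm:sausage}
If $n\ge15$ and $X\subset\R^n$ is a packing with $N\ge1$ points, then
$\delta_1(X)\le\delta_1(S_N)$, with equality only when $X$ is a sausage.
\end{theorem}

We do not settle the cases $5\le n\le14$, nor the analogue of
Theorem~\ref{thm:main} for $E_8$.

The Leech lattice enters the proof through the following function. We use the
Fourier transform
$\widehat f(y)=\int f(x)e^{-2\pi i\langle x,y\rangle}\,dx$, and write $f(r)$
for the value of a radial function at radius $r$.

\begin{theorem}[Cohn, Kumar, Miller, Radchenko, and Viazovska
\cite{CKMRV}]\label{thm:magic}
There is a real, radial Schwartz function $f$ on $\R^{24}$ with
$f(0)=\widehat f(0)=1$, with $\widehat f\ge0$, and with $f(r)\le0$ for
$r\ge2$. It satisfies $\widehat f(r)=1-\frac{205}{156}r^2+O(r^4)$ as $r\to0$.
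\end{theorem}

We also need some classical geometry, for which our reference is \cite{S}.
Throughout the paper $X$ is a packing with $N$ points and $C=\conv X$. Each
$z\in\R^n$ can be written as $z=p+v$, where $p$ is the point of $C$ nearest
to $z$. Then $p$ lies in the relative interior of a face $G$ (possibly $C$
itself), and $v$ lies in the normal cone of $G$, so that
\begin{equation}\label{eq:normal}
\langle v,p-x\rangle\ge0\qquad\text{for all }x\in C.
\end{equation}
If $\dim G=n-j$, the part of the normal cone with $|v|\le t$ has
$j$-dimensional volume $\theta_G\kappa_jt^j$, where $\theta_G$ is the
external angle and $\kappa_0=1$. Let $\Phi_i$ be the sum, over the
$i$-dimensional faces $G$, of $\theta_G$ times Lebesgue measure on $G$. Its
total mass is the intrinsic volume $V_i=V_i(C)$. We have $V_0=1$ and
Steiner's formula
\[
\vol(C+\rho B)=\sum_{j=0}^n\kappa_j\rho^jV_{n-j}.
\]
Finally, set $w_x(p)=\max\{0,1-|p-x|^2/2\}$. Blichfeldt's inequality
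\cite{B} says that
\begin{equation}\label{eq:blich}
\sum_{x\in X}w_x(p)\le1\qquad\text{for all }p\in\R^n.
\end{equation}
It holds because any $m$ points of $X$ satisfy
$4m(m-1)\le\sum_{x,x'}|x-x'|^2\le2m\sum_x|x-p|^2$. At most $n+1$ terms in
\eqref{eq:blich} are nonzero, since the corresponding vectors $x-p$ have
pairwise negative inner products.

In Sections~\ref{sec:fourier} and~\ref{sec:cover} we prove two upper bounds
for $N$, each linear in the intrinsic volumes. The first has exactly the
right coefficient of $V_{24}$, and the second is effective when $C$ is small
or flat. In Section~\ref{sec:proof} the Alexandrov--Fenchel inequality shows
that one of them suffices unless $C$ is close to a segment, a case that can
be handled directly. Section~\ref{sec:other} proves
Theorem~\ref{thm:sausage}, and the appendix contains two inequalities for
$f$.

\section{The Fourier bound}\label{sec:fourier}

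In this section $n=24$. Define
\[
F(r)=\int_{|y|\le r}f(y)\,dy.
\]
Since $f$ has integral $1$ and is nonpositive beyond radius $2$, we have
$F(r)\ge1$ for $r\ge2$. Lemmas~\ref{lem:Flower} and~\ref{lem:Fint} show that
\begin{equation}\label{eq:F}
F(r)\ge-0.06\quad\text{and}\quad\int_0^r\big(1-F(s)\big)\,ds\ge0
\qquad\text{for all }r\ge0.
\end{equation}
Let $\omega$ be the uniform probability measure on the unit sphere. We start
with a version of the argument of Cohn and Elkies \cite{CE} for a bounded
container.

\begin{lemma}\label{lem:container}
If $K$ is a convex body containing $X$ in its interior, then
\[
N\le\vol(K)+2.12\sum_{x\in X}\omega\{u:x+2u\notin K\}.
\]
\end{lemma}

\begin{proof}
Let $\mu$ be counting measure on $X$ minus Lebesgue measure on $K$. Then
$\iint f(x-y)\,d\mu(x)\,d\mu(y)=\int\widehat f\,|\widehat\mu|^2\ge0$.
Expanding the left side and using $\sum_{x,y\in X}f(x-y)\le N$ gives
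\begin{equation}\label{eq:expand}
N\le\int_K\int_Kf(y-z)\,dy\,dz
+2\sum_{x\in X}\left(1-\int_Kf(z-x)\,dz\right).
\end{equation}

Let $r(x,u)$ be the distance from $x$ to the boundary of $K$ in the direction
$u$. In polar coordinates about $x$, the expression in parentheses is
$\int\big(1-F(r(x,u))\big)\,d\omega(u)$. The integrand is nonpositive when
$x+2u\in K$, and it is always at most $1.06$.

It remains to bound the double integral by $\vol(K)$. For $z\in u^\perp$, let
$\ell(u,z)$ be the length of $K\cap(z+\R u)$. Then
\[
\vol\big(K\cap(K+ru)\big)=\vol(K)-\int_{u^\perp}\min\{r,\ell(u,z)\}\,dz.
\]
The double integral equals $\int f(y)\vol(K\cap(K+y))\,dy$, and
$\int_0^\infty\min\{r,\ell\}\,dF(r)=\int_0^\ell(1-F(s))\,ds$. It is therefore
equal to
\[
\vol(K)-\int\!\int_{u^\perp}\int_0^{\ell(u,z)}\big(1-F(s)\big)\,ds\,dz\,d\omega(u),
\]
which is at most $\vol(K)$ by \eqref{eq:F}.
\end{proof}

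When $K$ is a parallel body of $C$, the error term can be estimated by
intrinsic volumes.

\begin{lemma}\label{lem:fourier}
Let $e_0=0$, $e_1=\sqrt2$, and $e_j=(5/2)^{j/2}$ for $j\ge2$. Then
\[
N\le\sum_{j=0}^{24}\big(1.17^j+0.04\,e_j\big)\kappa_jV_{24-j}.
\]
\end{lemma}

\begin{proof}
Take $K=C+1.17B$, and for $x\in X$ let
\[
Z_x=\big\{z:|z-x|^2\le5/2\text{ and }\dist(z,C)^2>1/2\big\}.
\]
Suppose $x+2u\notin K$ and $1.54\le r\le\sqrt{5/2}$. Then
$\dist(x+ru,C)>1.17-0.46>1/\sqrt2$, so $x+ru\in Z_x$. The spherical shell
with these radii has volume
$\kappa_{24}\big(2.5^{12}-1.54^{24}\big)=53.9\dots$, and hence
\[
\omega\{u:x+2u\notin K\}\le\vol(Z_x)/53.
\]

If $z=p+v$ lies in $Z_x$, then \eqref{eq:normal} gives
$|v|^2+|p-x|^2\le5/2$, and so $1/2<|v|^2\le1/2+2w_x(p)$. Integrating over $v$
first, we find that
\[
\vol(Z_x)\le\sum_{j=1}^{24}\kappa_j\int
\Big(\big(\tfrac12+2w_x(p)\big)^{j/2}-\big(\tfrac12\big)^{j/2}\Big)\,
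d\Phi_{24-j}(p).
\]
The integrand is at most $e_jw_x(p)$, by concavity in $w_x(p)\in[0,1]$ when
$j=1$ and by convexity when $j\ge2$. Thus \eqref{eq:blich} yields
$\sum_x\vol(Z_x)\le\sum_je_j\kappa_jV_{24-j}$. Since $2.12/53=0.04$, the
result follows from Lemma~\ref{lem:container} and Steiner's formula.
\end{proof}

The choice $K=C+2B$ would remove the error term altogether and give the known
bound for $\rho=2$. A much smaller container is affordable because, in
twenty-four dimensions, few directions are close to any given normal vector.
The radius $1.17$ was chosen to keep $1.17+0.04\sqrt2$ below $\rho_0$.

\section{The covering bound}\label{sec:cover}

Our second inequality holds in $\R^n$ for every $n\ge5$ and makes no use of
$f$. It is a variant of Blichfeldt's method, which was adapted to finite
packings by Gritzmann \cite{Gri} and to parallel bodies by G.~Fejes T\'oth
and Kuperberg \cite{FK}. The additional step here is a nonlinear dilation of
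$C$ about each center.

Set $\gamma=5/(n+1)$, and for $0\le m\le n/2$ let
\[
M(m)=\sup_{0<y\le1}y^m\big(1-(1-\gamma)y\big)^{n/2+1-m}.
\]
We have $M(0)=1$, and for $m>0$ the supremum is attained at
\begin{equation}\label{eq:argmax}
y=\min\left\{1,\frac{m}{(n/2+1)(1-\gamma)}\right\}.
\end{equation}
As a supremum of log-linear functions of $m$, the function $M$ is log-convex.

\begin{lemma}\label{lem:cover}
Let $b_j=5M(j/2)$ for $j=0,1$ and $b_j=M(j/2-1)$ for $2\le j\le n-1$. Then
\[
N-1\le\frac1{\gamma^2\kappa_n}\sum_{j=0}^{n-1}2^{(j-n)/2}\,b_j\,\kappa_jV_{n-j}.
\]
\end{lemma}

\begin{proof}
Fix $x\in X$, and translate so that $x=0$. For $s\ge0$ put
\[
w=\max\{0,1-s^2/2\},\qquad D=\gamma+(1-\gamma)w,\qquad
a(s)=\sqrt{\frac{\gamma}{2D}},\qquad y=\frac wD.
\]
The function $a$ is continuous and nondecreasing, and $sa(s)\ge1$ for
$s\ge\sqrt2$. For $s<\sqrt2$ we have $0<y\le1$ and
\begin{equation}\label{eq:identities}
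1-s^2a(s)^2=y,\qquad a(s)+sa'(s)=\frac{a(s)}D,\qquad
\frac\gamma D=1-(1-\gamma)y.
\end{equation}

Every $z\in\R^n$ has the form
\begin{equation}\label{eq:map}
z=a(|p|)\,p+v,
\end{equation}
with $p\in C$ and $v$ in the normal cone at $p$. To see this, let $p_\lambda$
be the point of $C$ nearest to $z/\lambda$. The map
$\lambda\mapsto a(|p_\lambda|)$ is continuous and takes
$[\sqrt{\gamma/2},1/\sqrt2]$ into itself, so it has a fixed point $\lambda$.
We take $p=p_\lambda$ and $v=z-\lambda p$.

Write $s=|p|$. By \eqref{eq:normal}, $|z|^2\ge s^2a(s)^2+|v|^2$. The open
unit ball is therefore covered by the images under \eqref{eq:map} of the
pairs $(p,v)$ with $s<\sqrt2$ and $|v|^2<y$.

Let $p$ range over a face $G$ of dimension $i=n-j$, and let $v$ range over
its normal cone. If $i=0$, the map \eqref{eq:map} has Jacobian $1$. If
$i\ge1$, let $\Pi$ be the orthogonal projection onto the linear space
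parallel to $G$. The derivative of \eqref{eq:map} is block triangular and is
the identity in the variable $v$. Its determinant is therefore that of
$p\mapsto a(|p|)\Pi p$ on $G$, which for $s>0$ is
\[
a(s)^{i-1}\left(a(s)+a'(s)\frac{|\Pi p|^2}{s}\right).
\]
This is positive and at most $a(s)^i/D$. Comparing volumes gives
\begin{equation}\label{eq:oneball}
\kappa_n\le\kappa_n\int_{s<\sqrt2}y^{n/2}\,d\Phi_0(p)
+\sum_{j=0}^{n-1}\kappa_j\int_{s<\sqrt2}\frac{y^{j/2}a(s)^{n-j}}{D}\,d\Phi_{n-j}(p).
\end{equation}

We now sum \eqref{eq:oneball} over $x\in X$, so that $s=|p-x|$ and
$w=w_x(p)$. Put $\eta=1-(1-\gamma)y$, and note that $w=\gamma y/\eta$. The
first integrand is $w\,y^{n/2-1}\eta/\gamma$. It is at most $w$, because
$y^{n/2-1}\eta$ is increasing on $[0,1]$ when $\gamma\ge2/n$. By
\eqref{eq:blich}, the first terms contribute at most $\kappa_nV_0=\kappa_n$.

By \eqref{eq:identities}, the other integrands are
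\[
\frac{y^{j/2}a(s)^i}{D}
=2^{-i/2}\gamma^{-1}y^{j/2}\eta^{i/2+1}
=2^{-i/2}\gamma^{-2}y^{j/2-1}\eta^{i/2+2}\,w.
\]
For $j\ge2$, the last expression and \eqref{eq:blich} bound their sum over
$x$ by $2^{-i/2}\gamma^{-2}M(j/2-1)$. For $j=0,1$ we use the middle
expression. There are at most $n+1=5/\gamma$ points $x$ with $s<\sqrt2$, so
the sum is at most $5\cdot2^{-i/2}\gamma^{-2}M(j/2)$. Integrating and
dividing by $\kappa_n$ proves the lemma.
\end{proof}

The constant dilation $a=1/\sqrt2$ would give a coefficient of $V_1$ that
grows like $\sqrt n$, while the sausage requires only $1/2$. Our choice of
$a$ spreads the integrands in \eqref{eq:oneball} more evenly along faces of
low dimension, and it keeps that coefficient below $0.64$ for every $n$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Neither of the two bounds is exact for sausages, so we treat packings near a
line separately. The following lemma holds in every dimension $n\ge2$.
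Results of this kind go back to \cite{BGW}.

\begin{lemma}\label{lem:thin}
If $V_2\le\frac25V_1$, then $N-1\le\frac12V_1+\frac12V_2$. If $V_2=0$, then
equality holds only for a sausage.
\end{lemma}

\begin{proof}
We may assume $N\ge2$. Let $S\subset C$ be a segment whose length $L\ge2$ is
the diameter of $C$. Let $C'$ be the projection of $C$ onto the hyperplane
orthogonal to $S$, and put $h=V_1(C')$. Since $V_1$ is monotone and Minkowski
additive, and $C$ lies in a translate of $S+C'$, we have $L\le V_1\le L+h$.
Monotonicity of mixed volumes and the projection formula for a mixed volume
involving a segment \cite[Chapter~5]{S} give
\[
V_2=\frac{\binom n2}{\kappa_{n-2}}V(C,C,B,\dots,B)
\ge\frac{\binom n2}{\kappa_{n-2}}V(C,S,B,\dots,B)=\frac{Lh}2.
\]
The hypothesis now implies $h/2\le\frac25(1+h/2)$, and so $h\le4/3$.

The diameter of $C'$ is at most $h$. The projections of the points of $X$
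onto $S$ are therefore at least $\sqrt{4-h^2}$ apart. Since
$(1-t^2)^{-1/2}\le1+t$ for $0\le t\le2/3$,
\[
N-1\le\frac L{\sqrt{4-h^2}}\le\frac L2+\frac{Lh}4\le\frac{V_1}2+\frac{V_2}2.
\]
If $V_2=0$, then $X$ is collinear, and equality forces all consecutive
distances to be $2$.
\end{proof}

For the rest of this section $n=24$, and $X$ is not a sausage. Put
\[
T_j=\kappa_j\rho_0^jV_{24-j}\qquad\text{for }0\le j\le24.
\]
From $\kappa_{22}=0.0073704\dots$, $\kappa_{23}=0.0038106\dots$, and
$\kappa_{24}=0.0019295\dots$ we obtain
\[
T_{22}=(0.782\dots)V_2,\qquad T_{23}=\tfrac12V_1,\qquad T_{24}=0.3129\dots\,.
\]
We will show that at least one of the following inequalities holds:
\begin{align}
N&<\sum_{j=0}^{24}T_j,\label{eq:A}\\
N-1&<\sum_{j=0}^{23}1.05^{\,j-23}\,T_j.\label{eq:B}
\end{align}

Let us first check that either one implies the theorem. By Steiner's formula,
\[
E(\rho)=\rho^{-23}\big(\vol(C+\rho B)-\vol(\conv S_N+\rho B)\big)
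\]
is a nonincreasing function of $\rho$. If \eqref{eq:A} holds, then
$\vol(C+\rho B)>N$ for $\rho\ge\rho_0$. Moreover $E(\rho_0)>0$ because
$T_{24}<1$, and so $E(\rho)>0$ for $\rho\le\rho_0$. If \eqref{eq:B} holds,
then $E(\rho)>0$ for $\rho=1.05\rho_0$, and hence for all smaller $\rho$. For
$\rho\ge1.05\rho_0$ we then have
\[
\vol(C+\rho B)>1.05^{24}\,T_{24}+1.05^{23}(N-1)>N,
\]
because $1.05^{24}>3.22$.

The Alexandrov--Fenchel inequality \cite[Section~7.3]{S} says that the
quermassintegrals $\kappa_jV_{24-j}/\binom{24}j$ form a log-concave sequence.
It follows that $j!\,T_j$ and $T_j$ are log-concave as well. Their terms are
positive precisely when $j\ge24-\dim C$. In particular, $jT_j/T_{j-1}$ is
nonincreasing wherever it is defined. We distinguish three cases.

\medskip\noindent\emph{Case 1: $0<T_6\le T_5$.}
Lemma~\ref{lem:fourier} and the inequality
$1.17+0.04\sqrt2<1.236<\rho_0$ give
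\[
N\le T_0+T_1+\sum_{j=2}^{24}h_jT_j,\qquad\text{where }
h_j=0.95^j+0.04\cdot1.28^j.
\]
The sequence $h_j$ is convex, and it has the following upper bounds:
\[
\begin{array}{c|ccccccc}
j&2&5&6&7&9&10&11\\\hline
h_j\le&0.97&0.92&0.92&0.93&1&1.08&1.18
\end{array}
\]
In particular, $h_j\le1$ for $2\le j\le9$. In the present case
$T_j\le(6/j)T_{j-1}$ for all $j\ge6$. Thus $T_5\ge T_6\ge\frac{35}9T_{10}$
and $T_7\ge\frac{10}3T_{10}$, and so
\[
\sum_{j=2}^9(1-h_j)T_j
\ge\left(0.16\cdot\frac{35}9+0.07\cdot\frac{10}3\right)T_{10}
\ge0.85\,T_{10}.
\]
Likewise $T_{11}\le\frac6{11}T_{10}$, and
$T_j\le\frac3{11}\big(\frac6{13}\big)^{j-12}T_{10}$ for $j\ge12$. For the
latter indices $h_j-1\le0.774\cdot1.28^{j-12}$. Hence
\[
\sum_{j=10}^{24}(h_j-1)T_j
\le\left(0.08+0.18\cdot\frac6{11}+\frac3{11}\cdot\frac{0.774}{1-7.68/13}\right)T_{10}
\le0.7\,T_{10}.
\]
Since $T_{10}>0$, this proves \eqref{eq:A}.

\medskip\noindent\emph{Case 2: $V_2\le\frac25V_1$.}
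Lemma~\ref{lem:thin} gives $N-1\le T_{23}+0.65\,T_{22}$, and the inequality
is strict if $T_{22}=0$. This proves \eqref{eq:B}.

\medskip\noindent\emph{Case 3: neither of the previous cases applies.}
We use Lemma~\ref{lem:cover}, in which now $\gamma=1/5$. Since
$2^{12}\kappa_{24}>7.9$ and $\sqrt2/\rho_0<1.1442$, it gives
\[
N-1\le\sum_{j=0}^{23}c_jT_j,\qquad\text{where }
c_j=\frac{25}{7.9}\,1.1442^j\,b_j.
\]
Evaluating at the point \eqref{eq:argmax} shows that
\begin{gather*}
M(1/2)<0.135,\qquad M(1)<0.037,\qquad M(19/2)<0.0043,\\
M(10)<0.0084,\qquad M(21/2)=5^{-5/2}.
\end{gather*}
These values lead to the following bounds:
\[
\begin{array}{c|cccccccc}
j&0&1&2&3&4&21&22&23\\\hline
c_j\le&16&2.5&4.2&0.65&0.25&0.25&0.52&1.26
\end{array}
\]
By log-convexity of $M$, we have $c_j\le0.25$ for all $4\le j\le21$. Because
$V_2>\frac25V_1$, we also have $T_{22}>0.62\,T_{23}>0$, and hence
$0.26\,T_{23}\le0.42\,T_{22}$. Therefore
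\begin{equation}\label{eq:middle}
N-1\le16T_0+2.5T_1+4.2T_2+0.65T_3+\frac14\sum_{j=4}^{21}T_j+0.94T_{22}+T_{23}.
\end{equation}

As we are not in Case~1, either $T_5<T_6$ or $T_0=\dots=T_6=0$. Either way
$T_{j-1}\le(j/6)T_j$ for $1\le j\le6$, so
\begin{equation}\label{eq:top}
T_0\le\tfrac5{324}T_5,\qquad T_1\le\tfrac5{54}T_5,\qquad
T_2\le\tfrac5{18}T_5,\qquad T_3\le\tfrac59T_5.
\end{equation}
Log-concavity also gives $T_j\ge\min\{T_5,T_{24}\}$ for $5\le j\le24$.

Suppose $T_5\le T_{24}$. By \eqref{eq:top}, the first four terms on the right
of \eqref{eq:middle} add up to at most
$2.1\,T_5\le\frac{2.1}{17}\sum_{j=5}^{21}T_j$. Thus
\[
N-1\le0.38\sum_{j=4}^{21}T_j+0.94T_{22}+T_{23}.
\]
This implies \eqref{eq:B}, since $1.05^{-19}>0.39$, $1.05^{-1}>0.95$, and
$T_{22}>0$.

Suppose instead that $T_5>T_{24}$. Then \eqref{eq:middle} and \eqref{eq:top}
give
\begin{align*}
\sum_{j=0}^{24}T_j-N
&\ge\frac34\sum_{j=5}^{21}T_j-15T_0-1.5T_1-3.2T_2-1\\
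&\ge\frac34\big(2T_5+15T_{24}\big)-1.26\,T_5-1>0,
\end{align*}
which is \eqref{eq:A}. All cases are now covered, and
Theorem~\ref{thm:main} follows.

\section{Proof of Theorem \ref{thm:sausage}}\label{sec:other}

When $\rho=1$ and $n\ge15$, the Fourier bound is not needed. Suppose $X$ is
not a sausage, and put $U_j=\kappa_jV_{n-j}/(2\kappa_{n-1})$. By Steiner's
formula, we must show that
\begin{equation}\label{eq:goal}
N-1<\sum_{j=0}^{n-1}U_j.
\end{equation}
Log-convexity of the gamma function gives
\[
\sqrt{\frac m{2\pi}}\le\frac{\kappa_{m-1}}{\kappa_m}\le\sqrt{\frac{m+1}{2\pi}}.
\]
Thus $U_{n-1}=V_1/2$ and $U_{n-2}\ge0.74\,V_2$. Lemma~\ref{lem:thin} settles
the case $V_2\le\frac25V_1$, so we may assume that
$U_{n-2}>0.59\,U_{n-1}$.

Lemma~\ref{lem:cover} gives $N-1\le\sum_{j<n}r_jU_j$, where
\[
r_j=\sqrt{\frac{2(n+1)}\pi}\;\gamma^{-2}\,2^{(j-n)/2}\,b_j.
\]
The number $r_0$ is a constant multiple of $(n+1)^{5/2}2^{-n/2}$. It
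decreases for $n\ge15$ and is less than $0.91$ at $n=15$. Next,
$M(1/2)\le\sup_y\sqrt y\,e^{-5y}<0.2$, so $r_1=\sqrt2M(1/2)r_0$ and
$r_2=\frac25r_0$ are also less than $1$.

For $j=n-1$ the point \eqref{eq:argmax} is $y=1$. Hence
$b_{n-1}=\gamma^{5/2}$ and $r_{n-1}=\sqrt{5/\pi}<1.27$. For $j=n-2$, the
substitution $t=(n/2-2)(1-y)$ gives
\[
b_{n-2}\le\gamma^3\max_{t\ge0}e^{-t}(1+2t/5)^3
=\gamma^3e^{-1/2}(6/5)^3<1.05\,\gamma^3.
\]
Hence $r_{n-2}<1.05\sqrt{5\gamma/(2\pi)}<0.53$. By log-convexity, $r_j<1$ for
all $2\le j\le n-2$. We conclude that
\[
\sum_{j=0}^{n-1}(1-r_j)U_j\ge0.47\,U_{n-2}-0.27\,U_{n-1}>0,
\]
which proves \eqref{eq:goal}.

\appendix
\section{Inequalities for the auxiliary function}

Here we prove \eqref{eq:F}. In addition to Theorem~\ref{thm:magic}, we use
one formula from Sections~3 and~4 of \cite{CKMRV}. The functions $f(r)$ and
$\widehat f(r)$ constructed there are real analytic, and for $r>2$,
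\begin{equation}\label{eq:difference}
f(r)-\widehat f(r)=-\frac{\sin^2(\pi r^2/2)}{32760\,\pi}
\int_0^\infty\psi_I(it)\,e^{-\pi r^2t}\,dt.
\end{equation}
Here
\[
\psi_I=\frac{7\Theta_{01}^{20}\Theta_{10}^8+7\Theta_{01}^{24}\Theta_{10}^4
+2\Theta_{01}^{28}}{\Delta^2},
\qquad
\Delta=\frac{(\Theta_{00}\Theta_{01}\Theta_{10})^8}{256},
\]
and the theta functions are given in terms of $Q=e^{-\pi t}$ by
\[
\Theta_{00}(it)=\sum_{m\in\mathbb Z}Q^{m^2},\quad
\Theta_{01}(it)=\sum_{m\in\mathbb Z}(-Q)^{m^2},\quad
\Theta_{10}(it)=\sum_{m\in\mathbb Z}Q^{(m+1/2)^2}.
\]
As $t\to\infty$, one has $\psi_I(it)=2e^{4\pi t}+O(e^{2\pi t})$.

\begin{lemma}\label{lem:positive}
For $\sqrt2\le r\le2$, we have $f(r)\ge0$.
\end{lemma}

\begin{proof}
Let $x$, $y$, $z$ be the values of $\Theta_{01}^4$, $\Theta_{10}^4$,
$\Theta_{00}^4$ at $it$, and put $\lambda=y/z$. Jacobi's identity $x+y=z$
gives
\[
0\le\psi_I(it)=\frac{2^{16}x(7yz+2x^2)}{y^4z^4}
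=\frac{2^{16}(2+\lambda-\lambda^2-2\lambda^3)}{y^4z}.
\]
The power series of $z$ in $Q$ has nonnegative coefficients and constant term
$1$, and $y=z-x$ is twice its odd part. Hence $\lambda\le y\le2(z-1)$, that
is, $2+\lambda\le2z$. Since $y\ge16Q$, it follows that
$\psi_I(it)\le2Q^{-4}=2e^{4\pi t}$.

For $\sqrt2<r<2$, analytic continuation of \eqref{eq:difference} yields
\[
f(r)-\widehat f(r)=\frac{\sin^2(\pi r^2/2)}{32760\,\pi}
\left(\frac2{\pi(4-r^2)}
+\int_0^\infty\big(2e^{4\pi t}-\psi_I(it)\big)e^{-\pi r^2t}\,dt\right).
\]
The right side is nonnegative, and so is $\widehat f(r)$. The endpoints
follow by continuity.
\end{proof}

\begin{lemma}\label{lem:Flower}
For all $r\ge0$, we have $F(r)\ge-0.06$.
\end{lemma}

\begin{proof}
The function $\widehat f$ is a radial probability density. By Fourier
inversion, each value of $f$ is an average of values of
$11!\,(2/s)^{11}J_{11}(s)$ with $s\ge0$. The first positive zero of the
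Bessel function $J_{11}$ is $15.58\dots$, and $|J_{11}|\le1$. Therefore
\[
f\ge-11!\,(2/15.5)^{11}>-0.007.
\]
The ball of radius $\sqrt2$ has volume less than $8$, so $F(r)\ge-0.056$ for
$r\le\sqrt2$. By Lemma~\ref{lem:positive}, $F$ is nondecreasing on
$[\sqrt2,2]$, and $F(r)\ge1$ for $r\ge2$.
\end{proof}

\begin{lemma}\label{lem:Fint}
For all $r\ge0$, we have $\int_0^r(1-F(s))\,ds\ge0$.
\end{lemma}

\begin{proof}
Since $f\le f(0)=1$, we have $F(s)\le\kappa_{24}s^{24}\le(4s/5)^{24}$. This
proves the lemma for $r\le5/4$, and it shows that
$\int_0^{5/4}(1-F(s))\,ds\ge1.2$. Writing $u_+=\max\{u,0\}$, it is now enough
to show that $\int_{5/4}^\infty(F(s)-1)_+\,ds\le1.2$.

The Taylor coefficient in Theorem~\ref{thm:magic} determines the second
moment of $f$:
\[
\int_0^\infty\big(1-F(s)\big)s\,ds=\frac12\int_{\R^{24}}|y|^2f(y)\,dy
=\frac6{\pi^2}\cdot\frac{205}{156}>0.79.
\]
By Lemma~\ref{lem:Flower}, the function $(1-F)_+$ is at most $1.06$, and it
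vanishes for $s\ge2$. Thus
\[
\frac54\int_{5/4}^\infty\big(F(s)-1\big)_+\,ds
\le\int_0^\infty\big(F(s)-1\big)_+s\,ds
\le\int_0^21.06\,s\,ds-0.79=1.33.
\]
Since $\frac45\cdot1.33<1.2$, the lemma follows.
\end{proof}

\end{document}
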